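\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{mtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question*}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Ent}{\mathcal{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Synchronization for continuous foliations]{Synchronization and unique ergodicity for continuous foliations of codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

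\begin{abstract}
We study leafwise Brownian motion on codimension one foliations whose leaves are smooth but whose holonomy is only continuous. We prove that a minimal set without transverse invariant measure carries exactly one harmonic measure, and that from each of its points the holonomy along almost every path contracts an interval exponentially fast. This removes, in codimension one, the differentiability hypothesis from a theorem of Deroin and Kleptsyn. The metric only needs to have modulus of continuity $|\log r|^{-\alpha}$ with $\alpha>1/2$, and the exponent $1/2$ is optimal.
\end{abstract}

\keywords{Foliation, harmonic measure, synchronization, invariance principle, Markovian random iteration, coupling.}
\subjclass[2020]{37C85, 57R30, 58J65, 37H12.}

\maketitle

\section{Introduction}

Let $\F$ be a codimension one foliation of a closed Riemannian manifold $M$, and let $\gamma$ be a Brownian path in one of its leaves. Sliding a short transversal $A_0$ along $\gamma$ produces transversals $A_s$ through the points $\gamma(s)$. For transversely $C^1$ foliations, Deroin and Kleptsyn \cite{DK} proved the following alternative for a minimal set $\M$. Either $\M$ supports a holonomy invariant transverse measure, or there is $b>0$ such that, for every starting point in $\M$ and almost every $\gamma$, one can choose $A_0$ and $C$ with
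\begin{equation}\label{sync}
\length(A_s)\le Ce^{-bs}\quad\text{for all } s\ge0 .
\end{equation}
In the second case, and for a H\"older metric, $\M$ carries a unique \emph{harmonic measure}, that is, a unique stationary measure for the leafwise Brownian motion \cite{Garnett}. Their work covers transversely conformal foliations of any codimension, and it sharpens an unpublished result of Thurston on the approach of neighbouring leaves.

The statement of this alternative involves no derivative, but its proof rests on the Lyapunov exponent of the derivative of the holonomy. The foliations met in topology often have only continuous holonomy, and Thurston's stability theorem \cite{Thurston} shows that this cannot always be repaired by a homeomorphism. As far as we know, it has remained open whether the alternative holds for them. We prove here that it does (Theorems \ref{minimal} and \ref{global}). In particular, \emph{a minimal codimension one foliation of class $C^{\infty,0}$ of a closed Riemannian manifold has exactly one harmonic measure}. In dimension three, every topological foliation by surfaces is isotopic to one of this class \cite{Calegari,KR}.

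For random compositions of circle maps, differentiability is known to be unnecessary. Synchronization of independent homeomorphisms goes back to \cite{Antonov,KN,DKN}, and Malicet \cite{Malicet} obtained the exponential estimate from an invariance principle for homeomorphisms. Matias \cite{Matias} then treated maps selected by a Markov chain. There the orbit is not a Markov chain, but the pair formed by the state of the driving chain and the orbit is one. Stationary measures of the pair are families of measures on the circle indexed by the state. They correspond to invariant measures of a skew product, to which the invariance principle applies.

Foliations have a similar structure. In a foliated chart with coordinates $(x,t)$, the leaf coordinate $x$ acts as the driving state and the transverse coordinate $t$ as the orbit. A harmonic measure is a family of transverse measures indexed by $x$, and it gives an invariant measure on path space. The new obstacle is that the law of $x$ depends on $t$. Neighbouring points are therefore not driven by the same noise, and there is no skew product over a fixed base. This rules out a direct use of \cite{Malicet,Matias}, both for the invariance principle and for the passage from almost every point to every point.

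We first adapt Malicet's argument to obtain an invariance principle for foliations (Theorem \ref{ip}). We then compare Brownian motions on neighbouring leaves by an asymptotic coupling, a method developed for stochastic PDE in \cite{Hairer,Mattingly,BKS}. The comparison needs a quantitative modulus of continuity in the transverse direction, which the foliation does not appear to have. It comes from the fact that, in codimension one, two disjoint smooth graphs that enclose a small volume are $C^1$-close.

The cost of the coupling is quadratic in the difference of the metrics. So the modulus $|\log r|^{-\alpha}$ with $\alpha>1/2$ suffices, which improves on the H\"older condition even for smooth foliations. This parallels the theorem of Johansson and \"Oberg on $g$-measures \cite{JO}. Deroin and Vernicos \cite{DV} used $g$-measures to show that uniqueness can fail for a continuous metric. Combining their idea with an example from \cite{BHS}, we show that it can fail for every $\alpha<1/2$ (Theorem \ref{sharp}).

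\subsection*{Organization of the paper}
Section \ref{results} contains the definitions and the statements. Theorem \ref{ip} is proved in Section \ref{secip}. The coupling is built in Section \ref{seccoupling} and applied in Section \ref{secmain} to prove Theorems \ref{minimal} and \ref{global}. Section \ref{secsharp} contains the example of Theorem \ref{sharp}.

\section{Statement of results}\label{results}

\subsection{Foliations and harmonic measures}
Let $M$ be a closed smooth manifold of dimension $d+1\ge2$. Distances and lengths refer to a fixed smooth metric on $M$. Throughout, $\F$ is a codimension one foliation of class $C^{\infty,0}$. This means that the local parametrizations $(x,t)\mapsto M$, with $x\in\mathbb R^d$ and $t\in\mathbb R$, are homeomorphisms onto open sets, are immersions in $x$, and have $x$-derivatives of all orders that are continuous in $(x,t)$. A \emph{leafwise metric} is a Riemannian metric $g$ on $T\F$ whose coefficients also have continuous $x$-derivatives of all orders.

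Let $\Delta$ be the Laplacian of the leaves and $D^s=e^{s\Delta}$. Let $\PP_p$ be the law of the diffusion with generator $\Delta$ started at $p$. It is a measure on the space of continuous paths $\gamma\colon[0,\infty)\to M$ lying in a leaf. We write $\sigma_s$ for the time shift and $\sigma=\sigma_1$. A probability measure on $M$ is \emph{harmonic} if it is invariant under every $D^s$, and \emph{ergodic} if it is extremal among harmonic measures. We use the following facts from \cite{Garnett,Candel}.
\begin{enumerate}
\item[(H1)] Every nonempty closed saturated set supports an ergodic harmonic measure.
\item[(H2)] A probability measure $m$ is harmonic if and only if in each foliated chart
$$dm=h(x,t)\,d\vol_t(x)\,d\nu(t),$$
where $\vol_t$ is the volume of the plaque and $h(\cdot,t)$ is positive and harmonic for $\nu$-almost every $t$.
\item[(H3)] If $m$ is ergodic, then $\PP_m=\int\PP_p\,dm(p)$ is invariant and ergodic under $\sigma_s$ for every $s>0$.
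\end{enumerate}
The leafwise form $\eta=d\log h$ does not depend on the chart. Following \cite{Kaimanovich}, we consider the entropy-type quantity
$$\Ent(m)=\int|\eta|^2\,dm .$$
It vanishes exactly when $m$ is the product of the leafwise volume with a holonomy invariant transverse measure. Such an $m$ is called \emph{completely invariant}.

\subsection{An invariance principle}
Fix a smooth line field $\N$ transverse to $\F$, and call its integral curves \emph{fibres}. An \emph{arc at $p$} is a short open segment of the fibre through $p$ that contains $p$. A \emph{transport} along a leafwise path $\gamma$ is a family $(A_s)_{s\ge0}$ of arcs at $\gamma(s)$ related by holonomy: for $s$ near any given time, the arcs $A_s$ cross the same plaques of a chart. We say that $\gamma$ \emph{contracts at rate $b$} if some transport along $\gamma$ satisfies \eqref{sync}.

\begin{mtheorem}\label{ip}
Let $g$ be any leafwise metric and let $m$ be an ergodic harmonic measure. Then $\PP_m$-almost every path contracts at every rate $b$ with $0<b<\Ent(m)$. In particular, either almost every path contracts exponentially, or $m$ is completely invariant.
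\end{mtheorem}

\begin{example}[The rate is sharp]
For the weak stable foliation of the geodesic flow of a closed hyperbolic surface, the Liouville measure is harmonic and $h$ is the Poisson kernel. Here $\Ent(m)=1$, which is also the exact rate of contraction.
\end{example}

\subsection{Unique ergodicity and local synchronization}
A leafwise metric is \emph{$\alpha$-log-H\"older} if it is the restriction to $T\F$ of a Riemannian metric on $M$ whose local coefficients have modulus of continuity $O(|\log r|^{-\alpha})$. The restriction of a smooth metric on $M$ has this property for every $\alpha$. Thus the next two theorems apply to every $\F$, with its induced metric.

We say that $\gamma$ is \emph{$m$-generic} if $S^{-1}\int_0^S\delta_{\gamma(s)}\,ds\to m$ weakly as $S\to\infty$.

\begin{mtheorem}\label{minimal}
Let $g$ be $\alpha$-log-H\"older with $\alpha>1/2$. Let $\M$ be a minimal set that supports an ergodic harmonic measure $m$ with $\Ent(m)>0$. This is always the case if $\M$ supports no transverse invariant measure. Then:
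\begin{enumerate}
\item[(i)] $m$ is the only harmonic measure supported on $\M$.
\item[(ii)] For every $p\in M$, $\PP_p$-almost every path that accumulates on $\M$ as $s\to\infty$ satisfies $\dist(\gamma(s),\M)\to0$, is $m$-generic, and contracts at every rate $b<\Ent(m)$.
\end{enumerate}
\end{mtheorem}

\begin{mtheorem}\label{global}
Let $g$ be $\alpha$-log-H\"older with $\alpha>1/2$, and suppose that $\F$ has no transverse invariant measure. Then $\F$ has finitely many minimal sets $\M_1,\dots,\M_k$. The probability $u_j(p)$ that the path from $p$ converges to $\M_j$ is continuous in $p$, and $\sum_ju_j=1$. If $m_j$ is the harmonic measure of $\M_j$, then for every continuous function $\phi$,
$$D^s\phi\longrightarrow\sum_{j=1}^k u_j\int\phi\,dm_j\quad\text{uniformly on $M$ as } s\to\infty .$$
\end{mtheorem}

So in this situation \eqref{sync} holds almost surely from every point of $M$, and the harmonic measures are the convex combinations of the $m_j$. For minimal foliations no assumption on invariant measures is needed.

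\begin{corollary}\label{cor}
If all leaves of $\F$ are dense and $g$ is $\alpha$-log-H\"older with $\alpha>1/2$, then there is exactly one harmonic measure.
\end{corollary}

\subsection{Optimality of the exponent}

\begin{mtheorem}\label{sharp}
For every $\alpha\in(0,1/2)$ there are a $C^\infty$ codimension one foliation of a closed $3$-manifold, an $\alpha$-log-H\"older leafwise metric, and a minimal set that supports no transverse invariant measure and more than one harmonic measure.
\end{mtheorem}

\section{Proof of Theorem \ref{ip}}\label{secip}

\subsection{Charts}
Let $B$ be the open unit ball of $\mathbb R^d$, and let $|E|$ denote Lebesgue measure on the line. The letter $C$ stands for constants that may change from line to line. By the Gagliardo--Nirenberg inequality, for every $\varepsilon\in(0,1)$ there are $k$ and $C$ such that
\begin{equation}\label{GN}
\|\theta\|_{C^1(B)}\le C\|\theta\|_{L^1(B)}^{1-\varepsilon}\|\theta\|_{C^k(B)}^{\varepsilon}.
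\end{equation}

\begin{lemma}\label{atlas}
There are finitely many charts $(x_i,t_i)\colon U_i\to B\times T_i$ covering $M$, with $T_i$ bounded open intervals, and a constant $L\ge1$ with the following properties.
\begin{enumerate}
\item[(i)] There are smooth coordinates $(x_i,z_i)$ near $\overline{U_i}$ in which $\N$ is spanned by $\partial/\partial z_i$ and the plaque $\{t_i=t\}$ is a graph $z_i=\zeta_i(x_i,t)$. The chart extends to a foliated chart on a neighbourhood of $\overline{U_i}$.
\item[(ii)] On $U_i\cap U_j$ we have $x_j=\psi_{ij}(x_i)$ and $t_j=f_{ij}(t_i)$. Here $\psi_{ij}$ is a diffeomorphism, $f_{ij}$ is a homeomorphism defined on $t_i(U_i\cap U_j)$, and $|f_{ij}(E)|\le L|E|$ for all Borel sets $E$ in its domain.
\item[(iii)] For every $\varepsilon>0$, $\ \|\zeta_i(\cdot,t)-\zeta_i(\cdot,t')\|_{C^1(B)}\le C_\varepsilon|t-t'|^{1-\varepsilon}$.
\end{enumerate}
\end{lemma}

\begin{proof}
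Near any point, take smooth coordinates $(x,z)$ that straighten $\N$. By the implicit function theorem the nearby plaques are graphs $z=\zeta(x,t)$, where $\zeta$ is strictly increasing in $t$ and has continuous $x$-derivatives of all orders. Call a union of such graphs, over a ball and an interval, a box. Cover $M$ by finitely many boxes. Then cover it by $n_0$ much smaller boxes $U_i$ satisfying (i), so that any two that meet lie in one box of the first cover. If $(x,t)$ are the coordinates of that box, then on $U_i$ the map $x$ is an injective function of $x_i$ and $t$ is an injective function of $t_i$. The same holds on $U_j$. This gives (ii), apart from the Lipschitz bound.

We now change the transverse coordinates. On $T=\bigsqcup_iT_i$ define a measure by
$$\mu_0((t,t'))=\int_B\big(\zeta_i(x,t')-\zeta_i(x,t)\big)\,dx,\qquad t<t' \text{ in } T_i .$$
It is finite, has no atoms and has full support. Following a device of \cite{DKN}, put $L=2n_0$ and
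$$\mu(E)=\sum_{n\ge0}L^{-n}\sum_{f}\mu_0\big(f(E\cap\operatorname{dom}f)\big),$$
where the inner sum runs over the formal compositions $f$ of $n$ maps $f_{ij}$. At most $n_0^n$ of these start in a given $T_i$, so $\mu$ is finite. It has no atoms, $\mu\ge\mu_0$, and $\mu(f_{ij}(E))\le L\mu(E)$. Parametrize each $T_i$ by $\mu$. Then (ii) holds.

For $t<t'$, the function $\theta=\zeta_i(\cdot,t')-\zeta_i(\cdot,t)$ is positive. Hence $\|\theta\|_{L^1}=\mu_0((t,t'))\le|t-t'|$. Its $C^k$ norms are bounded uniformly in $t$ and $t'$, so (iii) follows from \eqref{GN}.
\end{proof}

Choose open sets $V_i$ that cover $M$, with $\overline{V_i}\subset U_i$. Choose $\delta>0$ so that every closed ball of radius $\delta$ lies in some $V_i$, and the closed $3\delta$-neighbourhood of $V_i$ lies in $U_i$. Let $\kappa(p)$ be the first index $i$ such that $V_i$ contains the closed $\delta$-ball about $p$, and put $\bar t(p)=t_{\kappa(p)}(p)\in T$.

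From now on, arcs have length at most $\delta$. If $p\in V_i$, an arc at $p$ thus lies in $U_i$ and has the form $\{x_i=x_i(p),\ t_i\in I\}$. Fix $r_0>0$ so small that $T_i$ contains the $r_0$-neighbourhood of $t_i(V_i)$, and that every segment $\{x_i=\mathrm{const},\ t_i\in I\}$ with $|I|\le r_0$ has length at most $\delta$.

The \emph{width} of an arc $A$ at $p$ is
$$w(A)=\max\{|t_i(A)|\colon p\in V_i\}.$$
By Lemma \ref{atlas}, $w(A)\le L|t_i(A)|$ whenever $A\subset U_i$, and $\length(A)\le C_\varepsilon w(A)^{1-\varepsilon}$. The \emph{exponent} of a path is
$$\lambda(\gamma)=\inf\ \limsup_{s\to\infty}\frac1s\log w(A_s),$$
where the infimum is over all transports along $\gamma$, and $\lambda(\gamma)=0$ if there is none. If $\lambda(\gamma)<-b$, then $\gamma$ contracts at rate $b$.

Over a compact time interval, a transport is given by a finite composition of maps $f_{ij}$. Hence all sufficiently small arcs can be transported over such an interval, in either direction and with uniformly small width. Subarcs of transported arcs can also be transported. It follows that $\lambda$ is a Borel function and that $\lambda\circ\sigma_s=\lambda$.

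\subsection{The holonomy as a random iteration}
Given $\gamma$, put $s_0=0$. Let $s_{k+1}$ be the first time after $s_k$ at which $\gamma$ is at distance $\delta$ from $\gamma(s_k)$, or $1$ if that is smaller. Let $N=N(\gamma)$ be the first index with $s_N=1$. With $i_k=\kappa(\gamma(s_k))$, define
$$f_\gamma=f_{i_{N-1}i_N}\circ\dots\circ f_{i_0i_1}.$$
This map sends $\bar t(\gamma(0))$ to $\bar t(\gamma(1))$. The holonomy up to time $n$ is $f_{\sigma^{n-1}\gamma}\circ\dots\circ f_\gamma$. From the choice of $r_0$ we get, by induction on $k$:
\begin{equation}\label{onestep}
\parbox{0.82\textwidth}{if $I\ni\bar t(\gamma(0))$ is an open interval with $L^{N+1}|I|\le r_0$, then the corresponding arc is transported over $[0,1]$, with width at most $L^{N+1}|I|$.}
\end{equation}
The leaves have uniformly bounded geometry. So there is $c>0$ such that, from any point, the probability of moving a distance $\delta$ before time $c$ is at most $1/2$. By the strong Markov property, $\sup_p\EE_pN<\infty$.

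Let $m$ be an ergodic harmonic measure. Apply (H2) in the extended charts to write $dm=h_i\,d\vol_t\,d\nu_i$ on $U_i$, normalized by $h_i(0,t)=1$. By the Harnack inequality, $\log h_i$ and $\eta$ are bounded on $U_i$. Hence $\nu=\sum_i\nu_i$ is a finite measure on $T$, and $\bar t_*m\le C\nu$.

\begin{remark}
The measures $h_i(x,\cdot)\nu_i$, indexed by the state $x$, play the part of the disintegration of a stationary measure in \cite[Proposition 3.1]{Matias}. The equation $\Delta h_i=0$ replaces the fixed point equation given there in terms of the dual transition probability. The heat kernel is its own dual with respect to the leafwise volume.
\end{remark}

Compare the two expressions for $m$ on $U_i\cap U_j$. We find that $\nu(f_{ij}(E))=\int_EJ_{ij}\,d\nu$, where for $\nu$-almost every $t$
\begin{equation}\label{RN}
J_{ij}(t)=h_i(p)/h_j(p)\quad\text{for all } p\in U_i\cap U_j \text{ with } t_i(p)=t .
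\end{equation}
In particular $\log J_{ij}$ is bounded, and the maps $f_{ij}$ preserve $\nu$-null sets. After discarding a saturated $m$-null set, we may assume that every $h_i$ is harmonic on every plaque and that \eqref{RN} holds everywhere. Let $J(\gamma)$ be the Jacobian of $f_\gamma$ with respect to $\nu$ at $\bar t(\gamma(0))$, given by the chain rule.

\begin{proposition}\label{drift}
We have $|\log J|\le CN$ and $\int\log J\,d\PP_m=-\Ent(m)$.
\end{proposition}

\begin{proof}
The bound is clear. By \eqref{RN},
\begin{align*}
\log J(\gamma)&=\sum_{k=0}^{N-1}\big(\log h_{i_k}(\gamma(s_{k+1}))-\log h_{i_{k+1}}(\gamma(s_{k+1}))\big)\\
&=\sum_{k=0}^{N-1}\big(\log h_{i_k}(\gamma(s_{k+1}))-\log h_{i_k}(\gamma(s_k))\big)+H(\gamma(0))-H(\gamma(1)),
\end{align*}
where $H(p)=\log h_{\kappa(p)}(p)$ is bounded. The two terms in $H$ have the same expectation, by stationarity. Since $h_i$ is harmonic, $\Delta\log h_i=-|\eta|^2$. By It\^o's formula, the last sum equals $-\int_0^1|\eta|^2(\gamma(s))\,ds$ plus a stochastic integral with bounded integrand. Taking expectations gives the result.
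\end{proof}

The next lemma converts estimates on $\nu(I)$ into estimates on $|I|$. A comparison of this kind is also a step in \cite{Malicet}.

\begin{lemma}\label{cover}
For $r\in(0,1)$ and $a>0$, let $\mathcal B(r,a)$ be the union of all open intervals $I\subset T$ with $|I|>r$ and $\nu(I)\le a$. Then $\nu(\mathcal B(r,a))\le Ca/r$.
\end{lemma}

\begin{proof}
There is a set of at most $C/r$ points that meets every interval longer than $r$. Consider the union of the intervals in question that contain a given one of these points. Each compact subset of this union is covered by two of the intervals, so the union has measure at most $2a$.
\end{proof}

\subsection{Proof of Theorem \ref{ip}}
Fix $0<b<b'<a<\Ent(m)$. It is enough to prove that $\lambda\le-b$ almost surely. For $r>0$ put
$$\Lambda_r(\gamma)=\sup_I\ \log\frac{\nu(f_\gamma(I))}{\nu(I)},$$
where $I$ ranges over the open intervals in the domain of $f_\gamma$ with $\bar t(\gamma(0))\in I$ and $|I|\le r$. Almost surely $\bar t(\gamma(0))$ lies in the support of $\nu$, so $\Lambda_r$ is well defined and $|\Lambda_r|\le CN$.

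There are only countably many maps $f_\gamma$. On the line, the Lebesgue differentiation theorem holds for any finite measure and for uncentred intervals. Hence $\Lambda_r\to\log J$ almost surely as $r\to0$. By Proposition \ref{drift} and dominated convergence, we can fix $r\in(0,r_0)$ with $\int\Lambda_r\,d\PP_m<-a$.

Put $S_n=\sum_{k<n}\Lambda_r\circ\sigma^k$. For almost every $\gamma$ there is $n_1$ such that, for all $n\ge n_1$:
\begin{enumerate}
\item[(a)] $\nu(T)e^{S_n(\gamma)}\le e^{-an}$;
\item[(b)] $\bar t(\gamma(n))\notin\mathcal B(e^{-b'n},e^{-an})$;
\item[(c)] $L^{N(\sigma^n\gamma)+1}e^{-b'n}\le e^{-bn}\le r$.
\end{enumerate}
Indeed, (a) follows from (H3) and Birkhoff's theorem. Item (b) follows from Lemma \ref{cover}, the bound $\bar t_*m\le C\nu$ and the Borel--Cantelli lemma. Item (c) holds because $N$ is integrable.

Choose an open interval $I_0\ni\bar t(\gamma(0))$ so small that its arc is transported up to time $n_1$, and that the intervals $I_{n+1}=f_{\sigma^n\gamma}(I_n)$ satisfy $|I_n|\le r$ for $n\le n_1$. Suppose that the arc has been transported up to a time $n\ge n_1$, with $|I_k|\le r$ for all $k<n$. The definition of $\Lambda_r$ and (a) give
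$$\nu(I_n)\le\nu(I_0)e^{S_n(\gamma)}\le e^{-an}.$$
By (b) we get $|I_n|\le e^{-b'n}$, which is at most $r$. By (c) and \eqref{onestep}, the transport continues over $[n,n+1]$ with width at most $e^{-bn}$. By induction it continues for all time, and $\lambda(\gamma)\le-b$. We have proved that
\begin{equation}\label{lam}
\lambda\le-\Ent(m)\qquad\PP_m\text{-almost surely},
\end{equation}
and the theorem follows. \qed

\section{Coupling paths on neighbouring leaves}\label{seccoupling}

In this section and the next, $g$ is $\alpha$-log-H\"older with $\alpha>1/2$. Our aim is the following statement.

\begin{proposition}\label{coupling}
Let $p\in M$, $b>0$ and $\varepsilon>0$. There is a neighbourhood $O$ of $p$ such that, for every $q\in O$, one can construct random leafwise paths $X$ and $Y$ on one probability space with these properties.
\begin{enumerate}
\item[(i)] The law of $X$ is $\PP_p$.
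\item[(ii)] The law of $Y$ differs from $\PP_q$ by at most $\varepsilon$ on every event.
\item[(iii)] Outside an event of probability at most $\varepsilon$, the inequality $\lambda(X)<-b$ implies
$$\sup_{s\ge0}\dist(X_s,Y_s)\le\varepsilon,\qquad\lim_{s\to\infty}\dist(X_s,Y_s)=0,\qquad\lambda(Y)<-b .$$
\end{enumerate}
\end{proposition}

The holonomy will keep $X$ and $Y$ close in the transverse direction. A drift added to $Y$ will keep them close along the leaves.

\subsection{A drift inequality}
Fix $\beta\in(1/2,\alpha)$ and put $\varpi(r)=(\log(e+1/r))^{-\beta}$, with $\varpi(0)=0$. Choose smooth functions $\chi_i$ on $M$, supported in $V_i$, with $\sum_i\chi_i^2=1$. Let $g_i$ be the matrix of $g$ in the coordinates $x_i$. Let $Z_1,\dots,Z_n$ be the leafwise vector fields given, in these coordinates, by the columns of the matrices $\chi_ig_i^{-1/2}$. The operator $\sum_kZ_k^2$ has the same principal symbol as $\Delta$. Therefore
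$$\Delta=\sum_{k=1}^nZ_k^2+Z_0$$
for a leafwise vector field $Z_0$. All these fields have bounded leafwise derivatives.

\begin{lemma}\label{coeff}
Let $\Phi$ be one of the maps $Z_1x_i,\dots,Z_nx_i,\Delta x_i$ from $U_i$ to $\mathbb R^d$. Then, for $p,q\in U_i$,
$$|\Phi(p)-\Phi(q)|\le C|x_i(p)-x_i(q)|+C\varpi(|t_i(p)-t_i(q)|).$$
\end{lemma}

\begin{proof}
The $x$-derivatives of $\Phi$ are bounded, so it suffices to vary $t$. The entries of $g_i(x,t)$ are values of the ambient log-H\"older metric, at the point $(x,\zeta_i(x,t))$, on the vectors $\partial_a+(\partial_a\zeta_i)\partial_z$. By Lemma \ref{atlas}(iii),
$$\|g_i(\cdot,t)-g_i(\cdot,t')\|_{C^0}\le C\big(\log(e+1/|t-t'|)\big)^{-\alpha}.$$
Inequality \eqref{GN} with $1-\varepsilon=\beta/\alpha$ bounds the $C^1$ norm of this difference by $C\varpi(|t-t'|)$. Now $\Delta x_i$ is a smooth function of $g_i$ and its first $x$-derivatives. Each $Z_kx_i$ is the product of some $\chi_j$, which is H\"older in $t$ by Lemma \ref{atlas}(iii), with a smooth function of $x$ and $g_i$. The lemma follows.
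\end{proof}

For $\dist(p,q)<2\delta$ we measure the leafwise and the transverse separation by
$$\rho(p,q)=\sum_i\chi_i(p)^2|x_i(p)-x_i(q)|^2,\qquad v(p,q)=\sum_i\chi_i(p)^2|t_i(p)-t_i(q)| .$$
The function $\rho$ is smooth and $v$ is continuous. We write $Z_k'$ and $Z_k''$ for $Z_k$ acting on the first and on the second variable.

\begin{lemma}\label{lyap}
There are $\delta'\in(0,\delta)$ and $K,C_1>0$ with the following property. Put $c_k=-KZ_k''\rho$ and
$$\mathcal L=\sum_{k=1}^n(Z_k'+Z_k'')^2+Z_0'+Z_0''+\sqrt2\sum_{k=1}^nc_kZ_k'' .$$
Then, on the set where $\dist(p,q)\le\delta'$,
$$\dist(p,q)\le C_1(\sqrt\rho+\sqrt v),\qquad\sum_kc_k^2\le C_1\rho,\qquad\mathcal L\rho\le-\rho+C_1\varpi(v)^2 .$$
\end{lemma}

\begin{proof}
Let $p\in V_i$ and $y=x_i(p)-x_i(q)$. If $\delta'$ is small, Lemma \ref{atlas}(ii) shows that $\rho$ is comparable to $|y|^2$ and $v$ is comparable to $|t_i(p)-t_i(q)|$, with uniform constants. The first inequality then follows from Lemma \ref{atlas}(iii).

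For fixed $p$, the function $\rho(p,\cdot)$ depends only on $x_i(q)$. It vanishes with its differential at $x_i(p)$, its Hessian there is uniformly positive definite, and its third derivatives are bounded. After decreasing $\delta'$, we get
\begin{equation}\label{grad}
C^{-1}\rho\le\sum_k(Z_k''\rho)^2\le C\rho ,
\end{equation}
because the middle term is the squared norm of the leafwise gradient in $q$.

Let $\mathcal L_0$ be $\mathcal L$ without its last sum. Put
$$\xi=\chi_i^2,\qquad a_k=Z_kx_i(p)-Z_kx_i(q),\qquad a_0=\Delta x_i(p)-\Delta x_i(q).$$
The product rule gives
$$\mathcal L_0\big(\xi(p)|y|^2\big)=(\Delta\xi)|y|^2+2\xi\Big(\langle y,a_0\rangle+\sum_{k\ge1}|a_k|^2\Big)+4\sum_{k\ge1}(Z_k\xi)\langle y,a_k\rangle .$$
By Lemma \ref{coeff}, $|a_k|\le C(\sqrt\rho+\varpi(v))$ for all $k\ge0$. Summing over $i$, we obtain $\mathcal L_0\rho\le C(\rho+\varpi(v)^2)$. Finally,
$$\mathcal L\rho=\mathcal L_0\rho-\sqrt2K\sum_k(Z_k''\rho)^2 .$$
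By \eqref{grad}, a large $K$ gives the third inequality. The second also follows from \eqref{grad}.
\end{proof}

\subsection{Proof of Proposition \ref{coupling}}
We first fix the constants. Choose $b'>b$ and $R$ so that, outside a set of $\PP_p$-measure $\varepsilon/3$, every path with $\lambda<-b$ has a transport with $w(A_s)\le Re^{-b's}$ for all $s$. Choose $\rho_0>0$ with $2C_1\sqrt{\rho_0}<\min(\varepsilon,\delta')$. Then choose $\theta_0>0$ with $\theta_0<\rho_0$, $\theta_0\le\varepsilon\rho_0/3$ and $C_1\theta_0\le\varepsilon^2$.

For $r>0$ put $\bar r(s)=\min(r,2Re^{-b's})$. Since $2\beta>1$, dominated convergence gives $\int_0^\infty\varpi(\bar r(s))^2ds\to0$ as $r\to0$. Fix $r<\min(r_0,\rho_0)$ such that
\begin{equation}\label{cost}
C_1\int_0^\infty\varpi(\bar r(s))^2\,ds\le\theta_0/2 .
\end{equation}
This is the only place where $\alpha>1/2$ is needed.

For small $\ell>0$, let $E_\ell$ be the set of paths from $p$ along which the arc given by $(\bar t(p)-\ell,\bar t(p)+\ell)$ is transported for all time, with $w(A_s)<\bar r(s)$. These sets increase as $\ell$ decreases. Their union contains every path having a transport with $w(A_s)\le Re^{-b's}$. Indeed, a small subarc has width less than $r$ over any given compact time interval. Fix $\ell$ with
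$$\PP_p(\{\lambda<-b\}\setminus E_\ell)\le2\varepsilon/3 .$$
Let $O$ be the set of $q$ such that $\dist(p,q)<\delta'$, $\rho(p,q)<\theta_0/2$, $v(p,q)<\bar r(0)$ and $|t_{\kappa(p)}(q)-\bar t(p)|<\ell$.

Let $q\in O$ and let $W$ be a standard Brownian motion in $\mathbb R^n$. On the leaves of $p$ and $q$, solve the Stratonovich equations
\begin{align*}
dX&=\sqrt2\sum_kZ_k(X)\circ dW^k+Z_0(X)\,ds, &X_0&=p,\\
dY&=\sqrt2\sum_kZ_k(Y)\circ\big(dW^k+c_k(X,Y)1_{\{s<\tau\}}\,ds\big)+Z_0(Y)\,ds, &Y_0&=q.
\end{align*}
Here $\tau$ is the first time at which $\rho(X_s,Y_s)\ge\rho_0$ or $v(X_s,Y_s)\ge\bar r(s)$. By the first inequality of Lemma \ref{lyap} and continuity,
\begin{equation}\label{close}
\dist(X_s,Y_s)<\min(\varepsilon,\delta')\quad\text{for } s\le\tau .
\end{equation}
So the equations make sense. Their solutions exist for all time, because the leaves are complete and the coefficients are bounded with bounded derivatives. The first equation gives (i).

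Write $\rho_s=\rho(X_s,Y_s)$. Up to time $\tau$ the pair $(X,Y)$ has generator $\mathcal L$. By Lemma \ref{lyap},
$$\rho_{s\wedge\tau}+\int_0^{s\wedge\tau}\rho_{s'}\,ds'+C_1\int_{s\wedge\tau}^\infty\varpi(\bar r(s'))^2\,ds'$$
is a nonnegative supermartingale. By \eqref{cost}, its initial value is at most $\theta_0$. Hence
\begin{equation}\label{three}
\PP\Big(\sup_{s\ge0}\rho_{s\wedge\tau}\ge\rho_0\Big)\le\frac\varepsilon3,\qquad\EE\int_0^\tau\rho_s\,ds\le\theta_0 .
\end{equation}
The supermartingale converges almost surely, so $\rho_{s\wedge\tau}$ converges. On $\{\tau=\infty\}$ its limit is $0$, by the second bound in \eqref{three}.

We now prove (ii). Fix $S<\infty$. The drift $(c_k1_{\{s<\tau\}})_k$ is bounded. By Girsanov's theorem, there is a probability $\mathbb Q$ under which the process driving $Y$ is a Brownian motion on $[0,S]$. Under $\mathbb Q$, the path $Y|_{[0,S]}$ has the law induced by $\PP_q$. The relative entropy of $\PP$ with respect to $\mathbb Q$ is
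$$\frac12\,\EE\int_0^{S\wedge\tau}\sum_kc_k^2\,ds\le\frac{C_1\theta_0}2\le\frac{\varepsilon^2}2 .$$
Pinsker's inequality gives (ii) for events that depend on $[0,S]$. The bound does not depend on $S$, so it holds for all events.

It remains to prove (iii). Assume that $X\in E_\ell$, with transport $(A_s)$, and that $\sup_s\rho_{s\wedge\tau}<\rho_0$. We claim that, for all finite $s\le\tau$,
\begin{equation}\label{inside}
t_i(Y_s)\in t_i(A_s)\quad\text{whenever } X_s\in V_i .
\end{equation}
By \eqref{close}, both $Y_s$ and $A_s$ lie in each such $U_i$. So the condition does not depend on $i$, by Lemma \ref{atlas}(ii). In a fixed chart, $t_i(Y_s)$ and $t_i(A_s)$ are locally constant in $s$. As \eqref{inside} holds at $s=0$, the claim follows by connectedness.

In particular $v(X_s,Y_s)\le w(A_s)<\bar r(s)$ for $s\le\tau$. Neither condition defining $\tau$ is ever met, so $\tau=\infty$. Then $\rho_s\to0$ and $v(X_s,Y_s)\to0$, which gives $\dist(X_s,Y_s)\to0$. The uniform bound is \eqref{close}.

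Finally, for $X_s\in V_i$ put $A_s'=\{x_i=x_i(Y_s),\ t_i\in t_i(A_s)\}$. By \eqref{inside} and $r<r_0$, this is an arc at $Y_s$. It lies within $2\delta$ of $X_s$, so it does not depend on $i$. The family $(A'_s)$ is a transport along $Y$, and $w(A_s')\le Lw(A_s)\le2LRe^{-b's}$. Thus $\lambda(Y)\le-b'<-b$. By \eqref{three} and the choice of $\ell$, the excluded events have total probability at most $\varepsilon$. \qed

\section{Proof of Theorems \ref{minimal} and \ref{global}}\label{secmain}

As in \cite{DK}, the point is that the typical behaviour from one point spreads to a neighbourhood. We use the following minimum principle.

\begin{lemma}\label{minp}
Let $u\colon M\to[0,1]$ be lower semicontinuous with $D^1u=u$, and let $\mathcal K$ be a nonempty closed saturated set. Then the set where $u|_{\mathcal K}$ attains its minimum is nonempty, closed and saturated.
\end{lemma}

\begin{proof}
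The set is nonempty and closed by semicontinuity. The function $u=D^1u$ is continuous on each leaf, and the heat kernel of a leaf is positive. So if the minimum is attained at $p$, it is attained on the whole leaf of $p$.
\end{proof}

\subsection{Proof of Theorem \ref{minimal}}
If $\M$ supports no transverse invariant measure, the ergodic measure given by (H1) is not completely invariant. This justifies the remark in the statement.

Fix $b\in(0,\Ent(m))$. Let $G$ be the set of paths $\gamma$ that are $m$-generic and satisfy $\dist(\gamma(s),\M)\to0$ and $\lambda(\gamma)<-b$. Put $u(p)=\PP_p(G)$. Since $\sigma_s^{-1}G=G$, the Markov property gives $D^su=u$.

We claim that $u$ is lower semicontinuous. Take $X$ and $Y$ as in Proposition \ref{coupling}. Outside an event of probability $\varepsilon$, if $X\in G$ then $Y$ is asymptotic to $X$ and $\lambda(Y)<-b$, so $Y\in G$. Hence $u(q)\ge u(p)-2\varepsilon$ for $q\in O$, which proves the claim.

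By Lemma \ref{minp} and minimality, $u$ is constant on $\M$. By \eqref{lam}, (H3) and Birkhoff's theorem, $u=1$ almost everywhere for $m$. Thus $u=1$ at every point of $\M$. If $m'$ is a harmonic measure on $\M$ and $\phi$ is continuous, then
$$\int\phi\,dm'=\iint\frac1S\int_0^S\phi(\gamma(s))\,ds\,d\PP_p(\gamma)\,dm'(p)\longrightarrow\int\phi\,dm .$$
This proves (i).

Now let $p\in M$. The process $u(\gamma(s))$ is the conditional probability of $G$ given the path up to time $s$. By L\'evy's law it converges $\PP_p$-almost surely to $1_G(\gamma)$. The set $\{u>1/2\}$ is an open neighbourhood of $\M$, and a path that accumulates on $\M$ visits it at arbitrarily large times. So almost every such path is in $G$. Letting $b$ increase to $\Ent(m)$ along a sequence, we obtain (ii). \qed

\subsection{Proof of Theorem \ref{global}}
Theorem \ref{minimal} applies to every minimal set $\M$. By its item (ii), the function $u$ in its proof is the probability $u_\M$ of converging to $\M$. This function is lower semicontinuous and $D^s$-invariant. It equals $1$ on $\M$ and $0$ on every other minimal set.

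Suppose that there are infinitely many distinct minimal sets $\M_n$. The set $\bigcap_k\overline{\bigcup_{n\ge k}\M_n}$ is nonempty, closed and saturated, so it contains a minimal set $\M$. The open set $\{u_\M>1/2\}$ then meets infinitely many $\M_n$, which is impossible. Hence there are finitely many minimal sets.

Apply Lemma \ref{minp} to $\sum_ju_j\le1$ on $M$. The set where this function is smallest contains a minimal set, on which it equals $1$. So $\sum_ju_j=1$ everywhere. Each $u_j$ is then upper semicontinuous as well, hence continuous.

Fix $b\in(0,\min_j\Ent(m_j))$. We have shown that $\PP_p(\lambda<-b)=1$ for every $p$. For continuous $\phi$ and $q\in O$, Proposition \ref{coupling} gives
$$\sup_{s\ge0}|D^s\phi(p)-D^s\phi(q)|\le\sup_{\dist(p',q')\le\varepsilon}|\phi(p')-\phi(q')|+4\varepsilon\|\phi\|_\infty .$$
So the family $\{D^s\phi\}_{s\ge0}$ is equicontinuous.

Let $\phi_\infty$ be a uniform limit of $D^s\phi$ along a sequence $s\to\infty$. The function $s\mapsto\max_{\M_j}D^s\phi$ is nonincreasing, with some limit $c$. Hence $\max_{\M_j}\phi_\infty=\max_{\M_j}D^1\phi_\infty=c$. Take $p\in\M_j$ with $D^1\phi_\infty(p)=c$. Positivity of the heat kernel forces $\phi_\infty=c$ on the leaf of $p$, and so on $\M_j$. Since $m_j$ is harmonic, $c=\int\phi\,dm_j$. Thus $D^s\phi\to\int\phi\,dm_j$ uniformly on $\M_j$.

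For general $p$, write $D^{s+s'}\phi(p)=\EE_p[D^s\phi(\gamma(s'))]$. Let first $s\to\infty$ and then $s'\to\infty$. The path converges to $\M_j$ with probability $u_j(p)$, so equicontinuity gives $D^s\phi(p)\to\sum_ju_j(p)\int\phi\,dm_j$. By equicontinuity again, the convergence is uniform. \qed

\subsection{Proof of Corollary \ref{cor}}
If some ergodic harmonic measure has $\Ent>0$, apply Theorem \ref{minimal} with $\M=M$. Otherwise all ergodic harmonic measures are completely invariant. By the Krein--Milman theorem, it then suffices to check the classical fact that two transverse invariant measures $\nu$ and $\nu'$ are proportional.

Since all leaves are dense, both measures have full support and no atoms. For small $a>0$, let $A_p^a$ be the arc at $p$ that has $\nu$-measure $a$ on each side of $p$. The function $p\mapsto\nu'(A^a_p)$ is continuous and constant on leaves, so it is constant. Thus the $\nu'$-measure of a short interval is a function of its $\nu$-measure. This function is additive and increasing, hence linear. \qed

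\section{Proof of Theorem \ref{sharp}}\label{secsharp}

We realize $g$-measures as harmonic measures on a Hirsch foliation \cite{Hirsch}. This idea is due to Deroin and Vernicos \cite{DV}. We work with an exceptional minimal set, so that any $g$-function on a full shift can be used and its modulus of continuity is kept. The input is the following theorem.

\begin{theorem}[Berger, Hoffman and Sidoravicius \cite{BHS}]\label{bhs}
Let $\alpha\in(0,1/2)$. There are $k\ge2$, a compact convex set $\Sigma$ of probability vectors with $k$ positive entries, and a map $\pi=(\pi_1,\dots,\pi_k)\colon\{1,\dots,k\}^{\mathbb N}\to\Sigma$ with two properties. First, $|\pi(\xi)-\pi(\xi')|\le Cn^{-\alpha}$ whenever $\xi$ and $\xi'$ agree in the first $n$ places. Second, there are two distinct probability measures $\nu$ such that
\begin{equation}\label{gm}
\nu(aE)=\int_E\pi_a\,d\nu\qquad\text{for all Borel sets $E$ and } 1\le a\le k,
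\end{equation}
where $aE$ is obtained by prefixing the symbol $a$ to the elements of $E$.
\end{theorem}

In \cite{BHS} the sequence of variations is shown to lie in $\ell^{1/\alpha}$. It is nonincreasing, so it is $O(n^{-\alpha})$.

Let $P$ be a closed disc with $k$ holes that are cyclically permuted by a rotation of order $k$. Near each boundary circle fix collar coordinates $(r,\theta)$, with $r\le0$ at the outer circle and $r\ge0$ at the inner ones. We choose them so that the rotation preserves $r$ and $d\theta$. A metric on $P$ is \emph{standard} if it equals $dr^2+d\theta^2$ near $\partial P$.

\begin{lemma}\label{pants}
There are $\Lambda>0$, standard metrics $g_\pi$ on $P$ and positive $g_\pi$-harmonic functions $h_\pi$, depending smoothly on $\pi\in\Sigma$, such that $h_\pi=1+r/\Lambda$ near the outer circle and $h_\pi=\pi_a(1+r/\Lambda)$ near the $a$-th inner circle.
\end{lemma}

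\begin{proof}
Fix distinct points $z_1,\dots,z_k\in\mathbb C$ and put $\Gamma(z)=\sum_a\pi_a\log|z-z_a|$. There are holomorphic coordinates $w_a$ near $z_a$ and $w$ near $\infty$, smooth in $\pi$, in which $\Gamma=\pi_a\log|w_a|$ and $\Gamma=\log|w|$. Take $R$ large, then $\Lambda$ large, and define $\epsilon_a$ by
$$\pi_a\log\epsilon_a=\log R-\Lambda(1-\pi_a).$$
The $\epsilon_a$ are small, uniformly in $\pi\in\Sigma$. Remove from the sphere the discs $\{|w|>R\}$ and $\{|w_a|<\epsilon_a\}$. On the remaining surface use the collar coordinates $r+i\theta=\log(w/R)$ and $r+i\theta=\log(w_a/\epsilon_a)$.

The function $h_\pi=1+(\Gamma-\log R)/\Lambda$ is harmonic and has the required form near the boundary. It is positive by the maximum principle. Take for $g_\pi$ a conformal metric, smooth in $\pi$, that is standard in the collars. Since $\Sigma$ is convex, this family of collared surfaces can be identified smoothly with $P\times\Sigma$.
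\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $J\subset S^1$ be a closed arc, and let $J_1,\dots,J_k$ be disjoint closed arcs in its interior. Choose a smooth covering $f\colon S^1\to S^1$ of degree $k$, with nonvanishing derivative, that maps each $J_a$ affinely onto $J$. Let $f_a\colon J\to J_a$ be the inverse branches. They generate a Cantor set $\mathcal C$, which we identify with $\{1,\dots,k\}^{\mathbb N}$ so that $f_a$ prefixes the symbol $a$.

Points of $\mathcal C$ that differ within the first $n$ symbols are at distance at least $e^{-Cn}$. So the map $\pi$ of Theorem \ref{bhs} is $\alpha$-log-H\"older on $\mathcal C$. Extend it to $J$, affinely on the gaps and constantly near the ends. The modulus is comparable to a concave function, so the extension is still $\alpha$-log-H\"older.

The mapping torus of the rotation of $P$ fibres over $S^1$, with fibres $P_t$. Its inner boundary circles form a connected $k$-fold covering of the base, which we identify with $f$. Thus each $t'\in S^1$ labels an inner circle of $P_{f(t')}$. Glue that circle to the outer circle of $P_{t'}$, by a rotation in $\theta$ depending smoothly on $t'$, and use $r$ as a coordinate across the seam. We obtain a closed $3$-manifold with a $C^\infty$ foliation whose leaves are unions of fibres $P_t$.

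The union $\M$ of the $P_t$ with $t\in\mathcal C$ is closed and saturated. It is minimal, because the images of any $t\in\mathcal C$ under compositions of the $f_a$ are dense in $\mathcal C$. A transverse invariant measure on $\M$ would give $\mathcal C=\bigsqcup_af_a(\mathcal C)$ a mass equal to $k$ times itself. So there is none.

Over $J$, identify the bundle with $P\times J$ so that the $a$-th inner circle of $P_t$ has label $f_a(t)$. Give $P_t$ the metric $g_{\pi(t)}$ for $t\in\bigcup_aJ_a$. For the other values of $t$, pass to a fixed rotation invariant standard metric by means of a smooth cutoff in $t$ supported in $J$. All these metrics are standard, so they fit together into a leafwise metric. It is $\alpha$-log-H\"older, as one sees by declaring $\N$ orthogonal to the leaves.

For $\nu$ satisfying \eqref{gm}, define a measure on $\M$ by
$$dm_\nu=h_{\pi(t)}\,d\vol_{g_{\pi(t)}}\,d\nu(t).$$
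Consider the seam between $P_t$ and $P_{t'}$, where $t'=f_a(t)$. With respect to $dr\,d\theta$, the measure is $\pi_a(t)(1+r/\Lambda)\,d\nu(t)$ on one side and $(1+r/\Lambda)\,d\nu(t')$ on the other. By \eqref{gm} these expressions agree. So $m_\nu$ has the local form (H2) everywhere, and its normalization is harmonic.

The projection of $m_\nu$ to $\mathcal C$ is $\nu$ times a positive continuous function that does not depend on $\nu$. Hence the two solutions of \eqref{gm} give distinct harmonic measures on $\M$.
\end{proof}

\section{Related and future work}
Our results do not decide the case $\alpha=1/2$. They also say nothing in higher codimension, since Lemmas \ref{atlas} and \ref{cover} both use the order of the transversal.

For a general leafwise metric, Theorem \ref{ip} still gives contraction from almost every point, while Theorem \ref{sharp} shows that uniqueness may fail. For Markovian random iterations, contraction from every point is obtained in \cite{Matias} without any uniqueness statement, by passing to limits of empirical measures. That argument uses that the noise does not depend on the point. We do not know a substitute for it when the coupling of Section \ref{seccoupling} is unavailable.

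\begin{question*}
Suppose that $\F$ has no transverse invariant measure, and let $g$ be an arbitrary leafwise metric. Does $\PP_p$-almost every path contract exponentially, for every $p\in M$?
\end{question*}

\end{document}
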